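\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.\;}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\bB}{\mathsf{B}}
\newcommand{\bD}{\mathsf{D}}
\newcommand{\Os}{O^{*}}
\newcommand{\Oms}{\Omega^{*}}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{inftheorem}{Informal Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Open Question}

\title{On the Computation of Equilibria in First-Price Auctions\\ with Independent Private Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

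\begin{document}
\maketitle

\begin{abstract}
We prove that computing an approximate Bayes-Nash equilibrium of a first-price auction with independent private values, discrete bids and uniform tie-breaking is PPAD-complete. This holds for mixed equilibria when the values are discrete, and for pure equilibria when they are continuous. Earlier PPAD-hardness results required subjective beliefs, correlated values, or a specially designed tie-breaking rule. For discrete values we also prove that deciding whether a pure equilibrium exists is strongly NP-complete. With $n$ bidders, both hardness results tolerate an additive error of $n^{-c}$, for every constant $c>0$. We show that this error cannot be made constant, by giving a polynomial-time approximation scheme for interim well-supported equilibria under arbitrary independent priors.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

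\section{Introduction}

In the textbook model of a first-price auction, which goes back to Vickrey~\cite{Vic61}, each bidder draws her value independently from a publicly known distribution. The highest bid wins, the winner pays what she bid, and ties are broken uniformly at random. This is the \emph{independent private values} (IPV) model. When the bids come from a finite set, the auction has a Bayes-Nash equilibrium: a pure one if the value distributions are continuous~\cite{Ath01}, and a mixed one if they are discrete.

Finding such an equilibrium is known to be PPAD-complete in three extensions of this model. The first gives the bidders \emph{subjective} beliefs about each other. It was treated by Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Po\c{c}as~\cite{FGHLP23} for continuous values, and by Filos-Ratsikas, Giannakopoulos, Hollender and Kokkalis~\cite{FGHK24} for discrete values. The second, due to Chen and Peng~\cite{CP23}, makes the \emph{tie-breaking rule} part of the input. The third, settled by Chen, Chen, Cui, Pires and Stockwell~\cite{CCCPS26}, allows \emph{correlated} values.

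Each of these extensions lets a reduction choose how particular bidders affect each other. The IPV model offers no such choice, because any two bidders face the same competition apart from one another. The following question was raised in~\cite{FGHLP23,FGHK24} and is still listed as open in~\cite{CCCPS26}.

\begin{question}
How hard is it to compute an equilibrium of a first-price auction with independent private values and uniform tie-breaking?
\end{question}

\subsection{Our Results and Discussion}

\subsubsection{Mixed Equilibria}
Our main result answers this question. It removes the subjective priors from the PPAD-completeness theorem of~\cite{FGHK24}.

\begin{inftheorem}\label{inf:ppad}
Computing an approximate mixed Bayes-Nash equilibrium of a discrete first-price auction with independent private values and uniform tie-breaking is PPAD-complete.
\end{inftheorem}

The formal statement is Theorem~\ref{thm:ppad}. It allows an error of $n^{-c}$, where $n$ is the number of bidders and $c>0$ is any constant, so there is no fully polynomial-time approximation scheme unless $\mathrm{PPAD}\subseteq\mathrm{FP}$. The same conclusion follows for pure equilibria with continuous values (Corollary~\ref{cor:cfpa}), which is the form of the question in~\cite{FGHLP23}.

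\subsubsection{Pure Equilibria}
With discrete values, a pure equilibrium need not exist. Deciding whether one does is NP-hard for subjective priors~\cite{FGHK24} and for correlated priors~\cite{FGHK25}. Our construction applies to this problem too.

\begin{inftheorem}\label{inf:np}
Deciding whether a discrete first-price auction with independent private values and uniform tie-breaking has a pure Bayes-Nash equilibrium is strongly NP-complete.
\end{inftheorem}

In fact, it is NP-hard to distinguish auctions with an exact pure equilibrium from auctions with no $n^{-c}$-approximate one (Theorem~\ref{thm:np}).

\subsubsection{Positive Results}
The hardness results of~\cite{FGHK24,CCCPS26} hold for a constant error. Under IPV, a constant error makes the problem tractable.

\begin{inftheorem}\label{inf:ptas}
Computing a well-supported mixed Bayes-Nash equilibrium of a discrete first-price auction with independent private values admits a polynomial-time approximation scheme (PTAS).
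\end{inftheorem}

The algorithm (Theorem~\ref{thm:ptas}) also finds an approximate pure equilibrium whenever an exact one exists. So the error $n^{-c}$ cannot be replaced by a constant in either of our hardness results, unless the corresponding class is tractable. The PTAS of~\cite{FGHK24} requires identical priors. That of~\cite{CP23} handles IPV, but bounds a bidder's regret only on average over her value, whereas ours bounds it at every value.

\subsubsection{Techniques}
As in~\cite{CP23}, we give each bidder a positive value only with a small probability, of order $\delta$, and expand the utilities in $\delta$. Under uniform tie-breaking, the first-order interaction is skew-symmetric, as in a zero-sum game. We use it only to impose linear constraints, which carry numbers unchanged along a long sequence of bids.

The hardness comes from the second-order term. Two bidders who are alone in choosing between two adjacent bids play a weak coordination game, and its two payoff coefficients can differ. We therefore create pairs of bids that all but two bidders skip. The linear constraints hand two of the carried numbers to these two bidders, and the skipping bidders carry all the numbers past them. Added together, the coordination games realise an arbitrary matrix.

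\subsection{Further Related Work}

For identically distributed values, efficient algorithms are given in~\cite{FGHK26}. The abstract of the revised version of that paper also announces a hardness result, described there as the first for independent private values and uniform tie-breaking. We have not seen its statement, and so we claim no priority for NP-hardness under IPV as such. Wang, Shen and Zuo~\cite{WSZ20} compute equilibria for discrete values and continuous bids, under a different tie-breaking rule.

Encoding a hard problem as a small perturbation of a game whose equilibria are understood is an established method; see~\cite{CDT09} for bimatrix games and~\cite{CDO15} for anonymous games. Cai and Daskalakis~\cite{CD11} showed that polymatrix games combining zero-sum and coordination edges are PPAD-complete, and our reduction has the same two ingredients. Our PTAS enumerates aggregate statistics of the profile, as do the schemes of~\cite{DP15,CP23}.

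\section{Preliminaries}

A \emph{discrete first-price auction} (DFPA) with IPV priors has $n\ge2$ bidders and bids $0=b_0<b_1<\dots<b_m\le1$. We call the index $k$ the \emph{level} of $b_k$. Bidder $i$ draws her value from a finite set $V_i\subset[0,1]$ with probability mass function $f_i$, independently of the others. All these numbers are rational and are listed in the input. Ties are always broken uniformly at random.

\subsection{The Auction Game}

A \emph{strategy} $\beta_i$ maps each $v\in V_i$ to a distribution $\beta_i(v)$ over levels. It is \emph{pure} if these distributions are point masses, and \emph{monotone} if, for $v<v'$, no bid used at $v$ exceeds a bid used at $v'$. As in~\cite{FGHLP23,CP23,FGHK24,CCCPS26}, strategies do not overbid: $\beta_i(v)$ uses only bids $b_k\le v$.

The \emph{tails} of a strategy profile are the probabilities $T_{i,k}$ that bidder $i$ bids at least $b_k$, with $T_{i,m+1}=0$. The winning probability and the interim utility of bidder $i$ at level $k$ are
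\begin{equation}\label{eq:H}
H_i(k,T)=\int_0^1\prod_{j\ne i}\bigl(1-tT_{j,k}-(1-t)T_{j,k+1}\bigr)\,dt,
\qquad u_i(k,T;v)=(v-b_k)H_i(k,T).
\end{equation}
To see this, let each bidder draw a uniform number in $[0,1]$, break ties in favour of the smallest number, and condition on the number $t$ drawn by $i$.

\begin{definition}[Equilibria]
A profile $\beta$ with tails $T$ is an \emph{$\eps$-approximate mixed Bayes-Nash equilibrium} (MBNE) if
\[
\mathbb E_{k\sim\beta_i(v)}\,u_i(k,T;v)\ \ge\ \max_l u_i(l,T;v)-\eps\qquad\text{for all $i$ and all $v\in V_i$.}
\]
It is \emph{$\eps$-well-supported} if the inequality holds for each single $k$ in the support of $\beta_i(v)$. The two notions agree for pure profiles, and we then speak of an \emph{$\eps$-PBNE}. An equilibrium is \emph{exact} if $\eps=0$.
\end{definition}

A \emph{continuous first-price auction} (CFPA) is defined in the same way, except that the values have piecewise constant densities on $[0,1]$. Its strategies are pure and monotone, and are represented by their jump points.

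\subsection{Known Results}

\begin{theorem}[{\cite[Lemmas 2.1 and 4.1--4.4]{FGHK24}}]\label{thm:known}\leavevmode
\begin{enumerate}
\item[(a)] Utilities in a DFPA are computable in polynomial time. For every $\eps>0$, a monotone $\eps$-well-supported MBNE exists, and finding one is in PPAD.
\item[(b)] Let $\eps\in[0,1]$. If at most $d$ bidders can have a positive value, then an $\eps^2/(8d)$-approximate MBNE can be converted in polynomial time into an $\eps$-well-supported one.
\item[(c)] From an IPV DFPA and $\eps'>0$, one can construct in polynomial time an IPV CFPA with the same bidders, whose $\eps$-PBNE can be converted in polynomial time into $(\eps+\eps')$-well-supported MBNE of the DFPA.
\item[(d)] From an IPV CFPA and $\eps'>0$, one can construct, in time polynomial in the input and $1/\eps'$, an IPV DFPA whose monotone $\eps$-well-supported MBNE can be converted in polynomial time into $(\eps+\eps')$-PBNE of the CFPA.
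\end{enumerate}
\end{theorem}

\section{A Framework for the Reductions}\label{sec:framework}

Both reductions produce auctions of the form described in this section. Let $N\ge2$ be the size of the instance that we reduce from. The construction has a small parameter $\delta$. The symbols $\Os(\cdot)$ and $\Oms(\cdot)$ hide factors bounded by fixed polynomials in $N$ that \emph{do not depend on $\delta$}; for vectors and matrices they apply entrywise. We choose $\delta$ last, as the reciprocal of a sufficiently large fixed power of $N$. Then each $\Os(\delta)$ bound in the proofs is smaller than each $\Oms(1)$ bound.

\subsection{Levels and Bids}

\begin{definition}[Frame]
A \emph{frame} has $n\ge4$ bidders, levels $1,\dots,m$, and a positive integer $K$, with $n,m,K=\Os(1)$. Two bidders $\bA$ and $\bB$ are \emph{large}, and the others are \emph{small}. Some pairs of levels $\{k,k+1\}$, with $k$ even, are \emph{heavy}, and all other levels are \emph{light}. Level $m$ is light, and at least two light levels lie between any two heavy pairs. A light level has weight $\gamma_k=1$. The two levels of a heavy pair have a common integer weight $\gamma_k=\gamma_{k+1}\in[K,3K]$.
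\end{definition}

Put $\eta=1/(100m)$ and $\eta'=\eta/(300K)$. Let $h_k=0$ if $k$ is heavy, $h_k=7$ if $k$ immediately precedes a heavy pair, and $h_k=1$ otherwise. We want bidder $i$ to bid at level $k$ with probability close to $\delta g_{i,k}$, where
\[
g_{\bA,k}=\gamma_k-\tfrac{n-2}{n-1}\eta h_k,\qquad
g_{\bB,k}=2\gamma_k-\tfrac{n-2}{n-1}\eta h_k,\qquad
g_{i,k}=\tfrac{1}{n-1}\eta h_k\quad\text{for small $i$.}
\]
The \emph{reference tails} are $T^0_{i,k}=\delta\sum_{l\ge k}g_{i,l}$, for $k\ge1$. Level $k$ is \emph{active} for $i$ if $g_{i,k}>0$. So all of the levels $1,\dots,m$ are active for the large bidders, and exactly the light ones are active for the small bidders. If $k\ge2$ is active for the bidder under discussion, then $k^-$ denotes her previous active level.

For $k\ge2$, write $\bar\gamma_k=(\gamma_{k-1}+\gamma_k)/2$, $\bar h_k=(h_{k-1}+h_k)/2$ and $d_{i,k}=\frac12\sum_{j\ne i}(g_{j,k-1}+g_{j,k})$. Then
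\begin{equation}\label{eq:d}
d_{\bA,k}=2\bar\gamma_k,\qquad d_{\bB,k}=\bar\gamma_k,\qquad d_{i,k}=3\bar\gamma_k-\eta\bar h_k\quad\text{for small $i$,}
\end{equation}
and all these numbers are at least $1$. The positive bids are defined by $b_1=\delta$, $\sigma_1=1/2$ and
\[
b_k=b_{k-1}+\delta\sigma_k\bar\gamma_k,\qquad
\sigma_k=\sigma_{k-1}+\begin{cases}\eta'&\text{if level $k-1$ is heavy,}\\ 1/(4m)&\text{otherwise.}\end{cases}
\]
Thus $\sigma_k\in[1/2,3/4]$ and $b_m=\Os(\delta)$.

If $T_{j,1}=\Os(\delta)$ for all $j$, then \eqref{eq:H} gives, for $k\ge1$ and $v\in[0,1]$,
\begin{equation}\label{eq:first}
u_i(k,T;v)=v-b_k-\frac v2\sum_{j\ne i}(T_{j,k}+T_{j,k+1})+\Os(\delta^2).
\end{equation}
In particular,
\begin{equation}\label{eq:U}
u_i(k,T^0;v)-u_i(1,T^0;v)=\delta\,U_i(k;v)+\Os(\delta^2),\qquad U_i(k;v)\coloneqq\sum_{l=2}^k(v\,d_{i,l}-\sigma_l\bar\gamma_l).
\end{equation}
For an active level $k\ge2$, the \emph{threshold} $\theta_{i,k}$ is the unique $v$ with $U_i(k;v)=U_i(k^-;v)$. The next lemma shows that, to first order, each bidder wants to use her active levels in order and to skip the others. Its proof is a calculation, given in Appendix~\ref{app:thresholds}.

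\begin{lemma}\label{lem:thresholds}
The thresholds of each bidder lie in $[1/6,3/4]$, and increase by at least $\eta'/2$ from one active level to the next. If $i$ is small, $\{l+1,l+2\}$ is a heavy pair and $k\in\{l+1,l+2\}$, then for every $v$,
\[
U_i(k;v)\le\max\{U_i(l;v),\,U_i(l+3;v)\}-\eta/25 .
\]
\end{lemma}

\subsection{The Priors}

\begin{definition}[Layout]
A \emph{switch} is a pair $e=(i,k)$ such that $k\ge2$ is active for $i$. It is \emph{odd} or \emph{even} according to the parity of $k$. A \emph{layout} is a set $E$ of switches, each with between one and four \emph{types}. A type has a \emph{size} $\omega>0$ and a \emph{bias} $\chi$. These may depend on $\delta$, but must be $\Os(1)$, and two biases at the same switch must differ by at least $\delta$. We write $2R_e$ for the total size of the types of $e$.
\end{definition}

Note that $k^-=k-1$ for every odd switch. For an even switch, $k^-$ is $k-1$ or $k-3$.

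A frame and a layout determine the priors. Bidder $i$ has the following values.
\begin{itemize}
\item[---] Each type of a switch $e=(i,k)\in E$ gives a value of probability $\delta^2\omega$. This value is the solution $v$ of the linear equation
\begin{equation}\label{eq:value}
u_i(k,T^0;v)-u_i(k^-,T^0;v)=\tfrac12\theta_{i,k}\,\delta^2\chi,
\end{equation}
rounded down to a multiple of $\delta^3$. Its \emph{home levels} are $k^-$ and $k$.
\item[---] Each active level $k$ gives an \emph{anchor} value, halfway between $\theta_{i,k}$ and the next threshold of $i$. At levels $1$ and $m$ we use $0$ and $1$, respectively, for the missing threshold. The only home level of the anchor is $k$. Its probability is $\delta g_{i,k}-\delta^2\sum_e R_e$, where the sum is over the at most two switches of $i$ whose types have $k$ as a home level.
\item[---] The remaining probability, which is $1-\Os(\delta)$, goes to the value $0$.
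\end{itemize}
The anchors have positive probability because $g_{i,k}=\Oms(1)$ at active levels. By \eqref{eq:U}, the slope of the left side of \eqref{eq:value} lies between $\delta/2$ and $\Os(\delta)$, and the solution is $\theta_{i,k}+\Os(\delta)$. Two types of the same switch have values $\Oms(\delta^2)$ apart. By Lemma~\ref{lem:thresholds}, the positive values of a bidder are therefore distinct and lie in $[1/12,1]$. In particular, they exceed every bid.

The difference $U_i(k;v)-U_i(k^-;v)$ equals $v-\theta_{i,k}$ times a number that is at least $1$. So Lemma~\ref{lem:thresholds} also shows that, if $k$ is a home level of a value $v$ of bidder $i$ and $l\ge1$, then
\begin{equation}\label{eq:margin}
U_i(k;v)-U_i(l;v)\ \begin{cases}=\Os(\delta)&\text{if $l$ is a home level of $v$,}\\ \ge\Oms(1)&\text{otherwise.}\end{cases}
\end{equation}
Call a profile \emph{regular} if every positive value bids only at its home levels. Let $\beta^0$ be the regular profile in which every type uses its two home levels with equal probability. Its tails are exactly $T^0$.

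\begin{lemma}[Regularity Lemma]\label{lem:regular}
In a regular profile, every positive value prefers each of its home levels to every non-home level by $\Oms(\delta)$. Every $\delta^4$-well-supported MBNE is regular.
\end{lemma}

\begin{proof}
The value $0$ always bids $0$, so \eqref{eq:first} applies to every profile. A value $v\ge1/12$ gets at most $v/n$ at level $0$, and $v-\Os(\delta)$ at each other level. Together with \eqref{eq:first}, \eqref{eq:U} and \eqref{eq:margin}, this proves the stated preference for any profile with $T=T^0+\Os(\delta^2)$. The types have total probability $\Os(\delta^2)$, so this includes all regular profiles. It remains to show that it also includes every $\delta^4$-well-supported MBNE $\beta$.

No positive value bids $0$ under $\beta$. For $l\ge1$, let $\Delta_{j,l}$ be the probability that $j$ bids at level $l$, minus $\delta g_{j,l}$. Then $\sum_l\Delta_{j,l}=0$, and \eqref{eq:first} gives, for positive values $v$ and $k\ge1$,
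\[
\frac{u_i(k,T;v)-u_i(k,T^0;v)}{v}=\frac12\sum_{j\ne i}\sum_l\sgn(k-l)\Delta_{j,l}+\Os(\delta^2).
\]
For tails $T'$, define
\[
\Psi(T')=\sum_i\sum_{v>0}\frac{f_i(v)}{v}\sum_{k\ge1}\bigl(\beta_i(v)(k)-\beta^0_i(v)(k)\bigr)\,u_i(k,T';v).
\]
The positive values have total probability $\Os(\delta)$. Hence the equilibrium condition gives $\Psi(T)\ge-\Os(\delta^5)$, and
\[
\Psi(T)-\Psi(T^0)=\frac12\sum_{i\ne j}\sum_{k,l}\sgn(k-l)\Delta_{i,k}\Delta_{j,l}+\Os(\delta^3)=\Os(\delta^3),
\]
because the summand changes sign when $(i,k)$ and $(j,l)$ are exchanged.

Let $\mu$ be the probability, summed over the bidders, of having a positive value and bidding at a non-home level. By \eqref{eq:U} and \eqref{eq:margin}, $\Psi(T^0)\le-\Oms(\delta)\mu+\Os(\delta^3)$. It follows that $\mu=\Os(\delta^2)$, and so $T=T^0+\Os(\delta^2)$.
\end{proof}

\subsection{The Game Between the Switches}

Fix a regular profile. A type of $e=(i,k)$ \emph{bids high} if it bids at level $k$, and \emph{bids low} if it bids at level $k^-$. Define $z_e\in[-R_e,R_e]$ by letting $R_e+z_e$ be the expected total size of the types of $e$ that bid high. Then $T=T^0+\delta^2\zeta$, where
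\[
\zeta_{i,l}=\begin{cases}z_e&\text{if $e=(i,k)\in E$ and $k^-<l\le k$,}\\0&\text{if there is no such switch.}\end{cases}
\]
We use this formula for arbitrary $z\in\mathbb R^E$ as well. Put
\[
Z_l=\sum_j\zeta_{j,l},\qquad X_{i,l}=Z_l-\zeta_{i,l},
\]
and define a matrix $S\in\mathbb R^{E\times E}$ by
\begin{equation}\label{eq:S}
(Sz)_e=X_{i,k^-}+X_{i,k^-+1}-X_{i,k}-X_{i,k+1}\qquad\text{for }e=(i,k).
\end{equation}
When $k^-=k-1$, this reads $(Sz)_e=X_{i,k-1}-X_{i,k+1}$. In particular, $S_{ee'}=0$ if $e$ and $e'$ are both odd.

The matrix $S$ is skew-symmetric. Indeed, let $e=(i,k)$ and $e'=(j,l)$. If $i=j$, then $S_{ee'}=0$. Otherwise, the coefficient of $z_{e'}$ in $\zeta_{j,r}+\zeta_{j,r+1}$ is $\sgn(l-r)-\sgn(l^--r)$, and so
\[
S_{ee'}=\sgn(l-k^-)-\sgn(l^--k^-)-\sgn(l-k)+\sgn(l^--k)=-S_{e'e}.
\]

The \emph{gain} of a type of $e=(i,k)$ with value $v$ is
\[
G=\frac{2}{\theta_{i,k}\,\delta^2}\bigl(u_i(k,T;v)-u_i(k^-,T;v)\bigr).
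\]
Since $\theta_{i,k}\ge1/6$, in a $\delta^4$-well-supported MBNE
\begin{equation}\label{eq:br}
\text{a type always bids high if $G>12\delta^2$, and always bids low if $G<-12\delta^2$.}
\end{equation}
The next lemma is a Taylor expansion of \eqref{eq:H}. It is proved in Appendix~\ref{app:expansion}.

\begin{lemma}[Expansion Lemma]\label{lem:expansion}
There is a matrix $Q\in\mathbb R^{E\times E}$ with entries $\Os(1)$ such that, in every regular profile, a type of $e$ with bias $\chi$ has gain
\[
G=\chi+(Sz)_e+\delta(Qz)_e+\Os(\delta^2+\delta|\chi|).
\]
If $e=(i,k)$ and $e'=(j,l)$ are both odd, then $Q_{ee'}=0$ unless $l=k$ and $j\ne i$. In that case,
\begin{itemize}
\item[---] $0\le Q_{ee'}\le3$ if $k$ is light;
\item[---] $Q_{ee'}=2\gamma_k$ if $k$ is heavy and $i=\bA$, and $Q_{ee'}=\gamma_k$ if $k$ is heavy and $i=\bB$.
\end{itemize}
\end{lemma}

\begin{remark}[Padding]\label{rem:pad}
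We may add to the finished auction any number of bidders whose value is always $0$. They leave the utilities at positive bids unchanged, and can only lower the utility of bidding $0$. So all the conclusions of this section remain true.
\end{remark}

\section{Mixed Equilibria}\label{sec:mixed}

This section proves the formal version of Informal Theorem~\ref{inf:ppad}.

\begin{theorem}\label{thm:ppad}
For every constant $c>0$, computing an $n^{-c}$-approximate MBNE of an $n$-bidder DFPA with IPV priors is PPAD-complete.
\end{theorem}

\subsection{The Source Problem}

An instance of \textsc{Pure-Circuit} consists of $N$ nodes and a set of gates. The nodes of each gate are distinct, and every node is an output of exactly one gate. A solution assigns $0$, $1$ or $\bot$ to each node, subject to the following rules.
\begin{itemize}
\item[---] \textsf{NOT}: if the input is $0$ or $1$, then the output is its negation.
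\item[---] \textsf{AND}: the output is $1$ if both inputs are $1$, and is $0$ if some input is $0$.
\item[---] \textsf{PURIFY}: at least one of the two outputs is $0$ or $1$. If the input is $0$ or $1$, then both outputs equal it.
\end{itemize}
Finding a solution is PPAD-complete~\cite{DFHM22}. We use the following consequence.

\begin{lemma}\label{lem:box}
Given $C\in\{-1,0,1\}^{N\times N}$ and $q\in\{0,\pm\frac12,-1\}^N$, it is PPAD-hard to find $x\in[-1,1]^N$ such that, for all $i$,
\begin{equation}\label{eq:box}
(Cx+q)_i\ge\tfrac12\ \Longrightarrow\ x_i=1,\qquad (Cx+q)_i\le-\tfrac12\ \Longrightarrow\ x_i=-1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $(Cx+q)_i$ be $-x_j$ if $i$ is the output of a \textsf{NOT} gate with input $j$, and $x_j+x_{j'}-1$ if it is the output of an \textsf{AND} gate with inputs $j,j'$. For the two outputs of a \textsf{PURIFY} gate with input $j$, use $x_j+\frac12$ and $x_j-\frac12$. Read $x_i=1$ as $1$, $x_i=-1$ as $0$, and anything else as $\bot$. Then \eqref{eq:box} implies all the rules. In particular, the first output of a \textsf{PURIFY} gate reads $1$ if $x_j\ge0$, and the second reads $0$ if $x_j\le0$.
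\end{proof}

\subsection{Construction of the Auction}

Fix $C$ and $q$, and extend $C$ by a zero row and a zero column with index $N+1$. Let $W=\{1,\dots,N+1\}$. The small bidders are the elements of $W$ and one more bidder $\bD$, so $n=N+4$. Set $m=4+6(N+1)^2$ and $K=48mn^5$.

Divide the levels $4,\dots,m-1$ into \emph{blocks} $\{p,\dots,p+5\}$, where $p=4,10,\dots,m-6$. Assign one block to each ordered pair $(a,a')\in W^2$. The last two levels of this block form a heavy pair of weight
\begin{equation}\label{eq:Gamma}
\Gamma_{aa'}=K\Bigl(2+\frac{2C_{a'a}-C_{aa'}}{3}\Bigr)\in[K,3K].
\end{equation}
The table lists all the switches, with $p$ the first level of the block of $(a,a')$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c||c|c}
even level & bidders with a switch & odd level & bidders with a switch\\\hline
$2$ & $\{\bA\}$ & $3$ & $W$\\
$p$ & $W$ & $p+1$ & $(W\setminus\{a\})\cup\{\bD\}$\\
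$p+2$ & $W\cup\{\bA\}$ & $p+3$ & $(W\setminus\{a'\})\cup\{\bA,\bD\}$\\
$p+4$ & $\{\bA,\bB\}$ & $p+5$ & $\{\bA,\bB\}$
\end{tabular}
\end{center}
The switches $(i,3)$ with $i\le N$ are the \emph{inputs}, and all other switches are \emph{auxiliary}. Each switch has a single type. For the input $(i,3)$, it has size $2$ and bias $\delta Kq_i$, so $R_e=1$. For an auxiliary switch, it has size $4n^2$ and bias $0$, so $R_e=2n^2$.

\subsection{Analysis}

We first show that the first-order term $Sz$ leaves the inputs free and determines all other coordinates from them. For $x\in\mathbb R^N$, write $x_{N+1}=-(x_1+\dots+x_N)$.

\begin{lemma}\label{lem:kernel}
There is a matrix $P\in\mathbb R^{E\times N}$, with entries of absolute value at most $2n$, such that:
\begin{enumerate}
\item[(a)] $SP=0$, the vector $Px$ vanishes on the even switches, and $(Px)_{(i,3)}=x_i$ for $i\le N$;
\item[(b)] in the block of $(a,a')$, we have $(Px)_{(\bB,p+5)}=-x_a$ and $(Px)_{(\bA,p+5)}=-x_{a'}$.
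\end{enumerate}
Moreover, the principal submatrix of $S$ on the auxiliary switches is invertible, and its inverse has entries $\Os(1)$.
\end{lemma}

\begin{proof}
Consider vectors $z$ that vanish on the even switches. For them, $\zeta_{j,l}=0$ whenever $l$ is even. So for an even switch $e=(i,k)$, equation \eqref{eq:S} becomes
\[
(Sz)_e=X_{i,k^-}-X_{i,k+1}.
\]
Prescribe the inputs $x$, and prescribe $(Sz)_e=\rho_e$ for every even switch $e$. We show that there is exactly one such $z$, by solving the equations in order of level.

The equation at level $2$ says $Z_3=X_{\bA,3}=-\rho_{(\bA,2)}$, and determines $z_{(N+1,3)}$. Now consider the block of $(a,a')$.
\begin{itemize}
\item[---] The equations at level $p$ prescribe $X_{i,p+1}$ for $i\in W$. Since $a$ has no switch at level $p+1$, we need $Z_{p+1}=X_{a,p+1}$. Hence $z_{(i,p+1)}=X_{a,p+1}-X_{i,p+1}$ for $i\in W\setminus\{a\}$. A unique choice of $z_{(\bD,p+1)}$ gives the required total $Z_{p+1}$. As $\bA$ has no switch at this level, $X_{\bA,p+1}=X_{a,p+1}$.
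\item[---] The equations at level $p+2$ prescribe $X_{i,p+3}$ for $i\in W\cup\{\bA\}$. In the same way, they have a unique solution at level $p+3$, and $X_{\bB,p+3}=Z_{p+3}=X_{a',p+3}$.
\item[---] The equations at level $p+4$ prescribe $X_{\bA,p+5}=z_{(\bB,p+5)}$ and $X_{\bB,p+5}=z_{(\bA,p+5)}$.
\end{itemize}
Each number prescribed in a block equals some $X_{j,3}$ with $j\in W$, minus a sum of at most $m$ entries of $\rho$. Therefore $\|z\|_\infty=\Os(\|x\|_\infty+\|\rho\|_\infty)$.

Let $Px$ be the solution for $\rho=0$. Then $X_{i,3}=X_{i,p+1}=X_{i,p+3}=-x_i$ for all $i\in W$ and all blocks, which gives (b). The vector $SPx$ vanishes on the even switches by construction. It vanishes on the odd ones because $S$ is zero between odd switches. This gives (a). If $x$ is a standard basis vector, then the coordinates of $Px$ that do not belong to $\bD$ have absolute value at most $2$, and those that do have absolute value at most $2n$.

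Finally, list the odd auxiliary switches before the even ones. The principal submatrix then has the form
\[
\begin{pmatrix}0&-S_1^{\top}\\ S_1&S_2\end{pmatrix}.
\]
The case $x=0$ above shows that $S_1$ is invertible and that $S_1^{-1}=\Os(1)$. The entries of $S_2$ are bounded by $4$, so block elimination proves the last claim.
\end{proof}

Next we show that, on the image of $P$, the second-order term is close to $KC$.

\begin{lemma}\label{lem:form}
For all $x\in[-1,1]^N$, we have $\|P^\top QPx-KCx\|_\infty\le K/4$.
\end{lemma}

\begin{proof}
The bilinear form $(Py)^\top Q(Px)$ involves only entries of $Q$ between odd switches. By Lemma~\ref{lem:expansion} and Lemma~\ref{lem:kernel}(b), the heavy levels contribute
\[
\sum_{a,a'\in W}\Gamma_{aa'}(2y_{a'}x_a+y_ax_{a'})
=\sum_{a,a'\in W}(\Gamma_{aa'}+2\Gamma_{a'a})\,y_ax_{a'}
=K\sum_{a,a'\in W}(6+C_{aa'})\,y_ax_{a'},
\]
where the last step uses \eqref{eq:Gamma}. Since $\sum_{a\in W}x_a=0$, this equals $Ky^\top Cx$. The light levels contribute at most $mn^2\cdot3\cdot(2n)^2=K/(4n)$, in absolute value, to each entry of $P^\top QP$.
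\end{proof}

\begin{lemma}\label{lem:decode}
In every $\delta^4$-well-supported MBNE, the numbers $x_i=z_{(i,3)}$, $i\le N$, satisfy \eqref{eq:box}.
\end{lemma}

\begin{proof}
The profile is regular by Lemma~\ref{lem:regular}, so $z$ is defined and $x\in[-1,1]^N$. Let $G,\chi\in\mathbb R^E$ be the vectors of gains and biases, and let $w=z-Px$. Then $w$ vanishes on the inputs. Since $SP=0$ and $\chi=\Os(\delta)$, Lemma~\ref{lem:expansion} gives
\begin{equation}\label{eq:G}
G=\chi+Sw+\delta Qz+\Os(\delta^2)=Sw+\Os(\delta).
\end{equation}

We claim that $w=\Os(\delta)$. By skew-symmetry $w^\top Sw=0$, and so $\sum_e w_eG_e=\Os(\delta)$. Let $e$ be auxiliary. If $|G_e|\le12\delta^2$, then its term in this sum is $\Os(\delta^2)$. Otherwise $z_e=2n^2\sgn(G_e)$ by \eqref{eq:br}, while $|(Px)_e|\le2nN\le2n^2-1$, so its term is at least $|G_e|$. It follows that $G_e=\Os(\delta)$ for every auxiliary $e$. By \eqref{eq:G}, the same holds for $(Sw)_e$. The last part of Lemma~\ref{lem:kernel} now proves the claim.

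In particular, $|z_e|<2n^2$ for every auxiliary $e$, and hence $|G_e|\le12\delta^2$ by \eqref{eq:br}. Therefore $(P^\top G)_i=G_{(i,3)}+\Os(\delta^2)$. Multiply the first equality in \eqref{eq:G} by $P^\top$. Using $P^\top S=-(SP)^\top=0$, $P^\top\chi=\delta Kq$ and $z=Px+\Os(\delta)$, we get
\[
G_{(i,3)}=\delta\,(Kq+P^\top QPx)_i+\Os(\delta^2).
\]
If $(Cx+q)_i\ge\frac12$, then Lemma~\ref{lem:form} gives $G_{(i,3)}\ge\delta K/4-\Os(\delta^2)>12\delta^2$, and so $x_i=1$. The other implication is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppad}]
Membership is Theorem~\ref{thm:known}(a). The auction above can be constructed in polynomial time. By Theorem~\ref{thm:known}(b) and Lemma~\ref{lem:decode}, any $\eps$-approximate MBNE with $\eps=\delta^8/(8(N+4))$ yields a solution of the problem in Lemma~\ref{lem:box}. This remains true after padding as in Remark~\ref{rem:pad}. Since $1/\eps$ is polynomial in $N$, polynomially many additional bidders bring their total number $n$ to $n^{-c}\le\eps$.
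\end{proof}

\subsection{Continuous Values}

\begin{corollary}\label{cor:cfpa}
For every constant $c>0$, computing an $n^{-c}$-PBNE of an $n$-bidder CFPA with IPV priors is PPAD-complete.
\end{corollary}

\begin{proof}
Membership is proved in~\cite{FGHLP23}. For hardness, apply Theorem~\ref{thm:known}(c), with $\eps'\le n^{-c}$, to the instances of Theorem~\ref{thm:ppad} for the exponent $c/2$. This suffices because $2n^{-c}\le n^{-c/2}$ for large $n$.
\end{proof}

\begin{remark}
Hardness for an inverse-polynomial error extends to \emph{ex-ante} equilibria, in which a bidder's regret is averaged over her value. Indeed, an ex-ante $\eps$-equilibrium of an IPV CFPA can be converted in polynomial time into a $(2n+10)\sqrt\eps$-PBNE~\cite[Section~2]{CP23}. So the hardness theorem of Chen and Peng holds with uniform tie-breaking, once polynomially many bids are allowed.
\end{remark}

\section{Pure Equilibria}\label{sec:pure}

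We now prove the formal version of Informal Theorem~\ref{inf:np}.

\begin{theorem}\label{thm:np}
Deciding whether a DFPA with IPV priors has an exact PBNE is strongly NP-complete. For every constant $c>0$, it is NP-hard to distinguish $n$-bidder instances that have an exact PBNE from those that have no $n^{-c}$-PBNE.
\end{theorem}

We reduce from graph $3$-colourability~\cite{GJ79}. Insert an isolated vertex after each vertex of the given graph, so that the vertices are $1,\dots,N$, with $N$ even and all even vertices isolated. If the graph is $3$-colourable, then it has a proper colouring $x\in\{-1,0,1\}^N$ with $x_{2j}=-x_{2j-1}$ for all $j$. We call such a colouring \emph{balanced}.

For each pair of vertices, one switch will hold the difference of their colours. If the pair is an edge, no pure strategy will be able to make this difference zero. The heavy levels serve to make the intended profile an exact equilibrium.

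\subsection{Construction of the Auction}

The small bidders are $1,\dots,N$. Let $p_a=4a-2$ for $1\le a\le N+1$, and set
\[
m=p_{N+1}+1,\qquad \tau=\frac1{100N},\qquad L=50N,\qquad K=3L(N+4).
\]
The heavy pairs are $\{p_a+2,p_a+3\}$ for $a\le N$, each of weight $K$. Let $o_a$ be $1$ for even $a$ and $0$ for odd $a$, and put
\[
\alpha_a=1-a\tau,\quad \ell_a=N+4-a,\quad y_a=\alpha_a\bigl(\tfrac12+\lfloor a/2\rfloor\bigr)+\tau,\quad
\nu_a=\begin{cases}\ell_1&\text{if }a=1,\\(\ell_a+o_a)/2&\text{if }a\ge2.\end{cases}
\]
The table lists the switches, with $i$ a small bidder and $j\in\{\bA,\bB\}$. For a balanced colouring $x$, it also gives the intended value of $z_e$, and a target $\hat F_e$ for
\[
F_e\coloneqq(Sz)_e+\delta(Qz)_e .
\]
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|l|l}
row & switch $e$ & intended $z_e$ & target $\hat F_e$\\\hline
1 & $(i,p_a)$, \ $i<a\le N+1$ & $\delta L\ell_a\,x_i$ & $\tau\,x_i$\\
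2 & $(i,p_a+1)$, \ $i<a\le N$ & $\alpha_a(x_a-x_i)$ & $\delta L\,(x_a-x_i)$\\
3 & $(i,m)$, \ $i\le N$ & $-\alpha_{N+1}\,x_i$ & $-3\delta L\,x_i$\\
4 & $(j,p_a+1)$, \ $a\le N$ & $\alpha_a(\frac12-\lfloor a/2\rfloor)\,x_a$ & $\delta L(\nu_a-\ell_{a+1}-o_a)\,x_a$\\
5 & $(j,p_a+2)$, \ $a\le N$ & $-\delta L\nu_a\,x_a$ & $-\tau\,x_a$\\
6 & $(j,p_a+3)$, \ $a\le N$ & $y_a\,x_a$ & $\delta(d_{j,p_a+3}\,y_a-L\nu_a)\,x_a$
\end{tabular}
\end{center}
In each row the two coefficients have the same sign. In row 4, the number $\nu_a-\ell_{a+1}-o_a$ is $1$ for $a=1$, and is $1-\nu_a\le-1$ for $a\ge2$. In row 6, we have $d_{j,p_a+3}\ge K$, $y_a\ge1/3$ and $\nu_a\le N+3$, so the target coefficient is at least $\delta L$. Each row can therefore be written as
\[
z_e=\rho_es_e,\qquad \hat F_e=\kappa_es_e,
\]
where $\rho_e,\kappa_e>0$ do not depend on $x$, and $s_e$ is one of $\pm x_i$, $\pm x_a$ and $x_a-x_i$. The even switches (rows 1 and 5) have $\rho_e=\Os(\delta)$ and $\kappa_e=\tau$. The odd switches have $\delta L\le\kappa_e=\Os(\delta)$.

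The \emph{states} of a switch are $-2,-1,0,1,2$, except that we delete the state $0$ from a switch in row 2 if $\{i,a\}$ is an edge. The \emph{position} of the state $s$ is $\pi_e(s)=\rho_es$, except that $\pi_e(\pm2)=\pm1$ for even switches. For every two consecutive states $s<s'$, the switch has a type $(s,s')$ with
\[
\text{size }\ \pi_e(s')-\pi_e(s)\qquad\text{and}\qquad\text{bias }\ -\kappa_e(s+s')/2 .
\]
This completes the layout. We say that $e$ \emph{is in state} $r$ if its types $(s,s')$ with $s'\le r$ bid high and the others bid low. In that case $z_e=\pi_e(r)$. By Lemma~\ref{lem:expansion}, in any regular profile the type $(s,s')$ has gain
\begin{equation}\label{eq:typegain}
F_e-\kappa_e(s+s')/2+\Os(\delta\kappa_e).
\end{equation}

\subsection{Analysis}

\begin{lemma}\label{lem:complete}
If the graph is $3$-colourable, then the auction has an exact PBNE.
\end{lemma}

\begin{proof}
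Let $x$ be a balanced colouring. Take the regular pure profile in which every switch $e$ is in state $s_e$. This state exists because the colouring is proper. By Lemma~\ref{lem:regular} and \eqref{eq:typegain}, it suffices to show that $|F_e-\hat F_e|\le\kappa_e/4$ for all $e$.

Since $x$ is balanced, $\sum_{i<a}x_i=-o_ax_a$ and $\sum_{i<a}(x_a-x_i)=2\lfloor a/2\rfloor x_a$. Hence $Z_{p_a+1}=\alpha_ax_a$ for $a\le N$, and $Z_m=0$. It follows that
\[
X_{i,p_a+1}=\alpha_ax_i\quad(i\le a\le N+1),\qquad X_{j,p_a+1}=(y_a-\tau)x_a\quad(a\le N).
\]
All even coordinates of $z$ are $\Os(\delta)$. So, up to $\Os(\delta)$, formula \eqref{eq:S} gives $F_e=(\alpha_{a-1}-\alpha_a)x_i=\tau x_i$ in row 1, and $F_e=(y_a-\tau)x_a-y_ax_a=-\tau x_a$ in row 5.

For the odd switches we compute, for $a\le N$,
\[
Z_{p_a}-Z_{p_a+2}=\delta L\Bigl(\ell_a\sum_{i<a}x_i-\ell_{a+1}\sum_{i\le a}x_i+2\nu_ax_a\Bigr)=\delta L(2\nu_a-\ell_{a+1}-o_a)x_a .
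\]
For $a\ge2$ this is $\delta Lx_a$. To obtain $(Sz)_e$ we subtract the bidder's own contribution, which is $\delta Lx_i$ in row 2 and $\delta L\nu_ax_a$ in row 4. In both rows this gives $(Sz)_e=\hat F_e$. In row 3, we have $(Sz)_e=X_{i,m-1}=-3\delta Lx_i=\hat F_e$.

Rows 2--4 are at light levels, and the coordinates of $z$ at any one of these levels have total absolute value at most $3N$. So in these rows Lemma~\ref{lem:expansion} gives $|\delta(Qz)_e|\le9N\delta+\Os(\delta^2)\le\delta L/4$.

In row 6, each small bidder contributes equally to $X_{j,p_a+2}$ and $X_{j,p_a+4}$, so $(Sz)_e=-\delta L\nu_ax_a$. By Lemma~\ref{lem:expansion} and \eqref{eq:d}, $\delta(Qz)_e=\delta d_{j,p_a+3}\,y_ax_a+\Os(\delta^2)$. Thus $F_e=\hat F_e+\Os(\delta^2)$.
\end{proof}

\begin{lemma}\label{lem:sound}
If the auction has a $\delta^4$-PBNE, then the graph is $3$-colourable.
\end{lemma}

\begin{proof}
The profile is regular by Lemma~\ref{lem:regular}. By \eqref{eq:typegain}, the gains of successive types of a switch decrease by at least $\kappa_e/2>24\delta^2$. So, by \eqref{eq:br}, every switch is in some state.

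Suppose that $e$ is in a state $s'>0$, and let $s$ be the preceding state. Then $s+s'\ge0$, and $F_e\ge\kappa_e(s+s')/2-\Os(\delta)$ because the type $(s,s')$ bids high. Negative states are symmetric. Hence $z_eF_e\ge-\Os(\delta)$ for all $e$, and an even switch in state $\pm2$ would have $z_eF_e\ge3\tau/2-\Os(\delta)$. But by skew-symmetry,
\[
\sum_ez_eF_e=\delta z^\top Qz=\Os(\delta).
\]
So no even switch is in state $\pm2$. Every even switch therefore has $z_e=\Os(\delta)$ and, by \eqref{eq:br} and \eqref{eq:typegain}, $|F_e|\le3\tau/2+\Os(\delta)$.

For the switches in row 1, formula \eqref{eq:S} now gives $|X_{i,p_{a-1}+1}-X_{i,p_a+1}|\le2\tau$. With $\xi_i=X_{i,m}$, we get $|X_{i,p_a+1}-\xi_i|\le2N\tau$ whenever $i\le a$.

For $i<a\le N$, let $s_{i,a}$ be the state of the switch $(i,p_a+1)$. Bidder $a$ has no switch at this level, so $\alpha_as_{i,a}=X_{a,p_a+1}-X_{i,p_a+1}$. Thus
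\[
|s_{i,a}-(\xi_a-\xi_i)|\le6N\tau<1/3 .
\]
Put $s_{1,1}=0$. The states are integers, so $s_{i,a}=s_{1,a}-s_{1,i}$ for all $i<a$. If $\{i,a\}$ is an edge, then this number is $\pm1$ or $\pm2$. Hence $a\mapsto s_{1,a}\bmod3$ is a proper colouring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Membership in NP follows from Theorem~\ref{thm:known}(a). Hardness follows from Lemmas~\ref{lem:complete} and~\ref{lem:sound}, after padding as in Remark~\ref{rem:pad} until $n^{-c}\le\delta^4$. Every bid, value and probability in the construction is a fraction whose denominator is bounded by a polynomial in $N$, so the hardness is strong.
\end{proof}

\section{An Approximation Scheme for IPV Auctions}\label{sec:ptas}

\begin{theorem}\label{thm:ptas}
Given a DFPA $\mathcal A$ with IPV priors and $\eps\in(0,1)$, each of the following can be done in time $(|\mathcal A|/\eps)^{O(1/\eps^2)}$:
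\begin{enumerate}
\item[(a)] compute a monotone $\eps$-well-supported MBNE;
\item[(b)] compute an $\eps$-PBNE, or correctly report that there is no exact PBNE.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:known}(d), part (a) also gives a PTAS for PBNE of IPV CFPAs.

Set $M=\lceil17/\eps\rceil$. In the next two lemmas, a value space may be a sorted list with repeated entries. A pure strategy assigns a bid to each entry, and monotonicity refers to the order of the list. The first lemma plays the role of the shrinkage lemmas of~\cite{CP23,FGHK24}. We let the retained bids depend on the equilibrium, so that approximate pure equilibria are preserved.

\begin{lemma}\label{lem:few}
If there is a (monotone) $(3/M)$-PBNE, then there is a (monotone) $(5/M)$-PBNE that uses at most $4M$ distinct levels.
\end{lemma}

\begin{proof}
In the given equilibrium, let the cost of level $k$ be the probability that the highest bid is $b_k$, plus the probability that the second highest of the $n$ bids is $b_k$. The costs sum to $2$. Starting from singletons, keep merging two adjacent intervals of levels whose union has cost at most $1/M$. At the end there are at most $4M$ intervals, and each is a singleton or has cost at most $1/M$. Lower every bid to the bottom of its interval. This preserves purity, monotonicity and the absence of overbidding.

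If $\{k\}$ is an interval, then $H_i(k,\cdot)$ does not change. Now let $J$ be a longer interval. Both before and after the change, the winning probability of $i$ at any level of $J$ lies between two fixed numbers: the probability that the highest opposing bid is below $J$, and the probability that it is not above $J$. These differ by at most the cost of $J$, because the highest opposing bid is the highest or the second highest bid overall. So the utility of any deviation rises by at most $1/M$, and the utility that a bidder actually obtains falls by at most $1/M$.
\end{proof}

\begin{lemma}\label{lem:search}
In time $(|\mathcal A|M)^{O(M^2)}$, one can either find a (monotone) $(17/M)$-PBNE or correctly report that there is no (monotone) $(3/M)$-PBNE.
\end{lemma}

\begin{proof}
Try every set $\Lambda$ of at most $4M$ levels, and consider pure strategies that use only $\Lambda$. Round each $f_i(v)$ down to a multiple of $1/(nM|V_i|)$, and let $\tilde T_i$ denote the tails of a strategy of $i$ computed with these rounded probabilities. They are within $1/(nM)$ of the true tails, and there are at most $(nM|V_i|+1)^{4M}$ possible vectors $\tilde T_i$.

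Put $r=1-1/(nM)$. For each level $k$ and each $t\in\{1/M,2/M,\dots,1\}$, let $\lambda_i(k,t)$ be the least integer $\lambda\ge0$ with
\[
r^{\lambda}\le1-t\tilde T_{i,k}-(1-t)\tilde T_{i,k+1}+1/(nM).
\]
Then $\lambda_i(k,t)\le(nM)^2$, and $r^{\lambda_i(k,t)}$ is within $2/(nM)$ of the corresponding factor in \eqref{eq:H}. Call $\lambda_i$ the \emph{signature} of the strategy, and $\lambda=\sum_i\lambda_i$ the signature of the profile. The entries are constant on each maximal interval of levels outside $\Lambda$, so there are only $(nM)^{O(M^2)}$ candidates for $\lambda$. The integrand in \eqref{eq:H} is monotone in $t$ and lies in $[0,1]$. Hence
\begin{equation}\label{eq:estimate}
\tilde H_i(k)\coloneqq\frac1M\sum_t r^{\lambda(k,t)-\lambda_i(k,t)}\qquad\text{satisfies}\qquad|\tilde H_i(k)-H_i(k,T)|\le\frac3M .
\end{equation}

Try every candidate $\lambda$. Together with $\tilde T_i$, it determines $\tilde H_i$. Call $\tilde T_i$ \emph{acceptable} if it comes from a (monotone) pure strategy on $\Lambda$ in which every value $v$ maximises $(v-b_k)\tilde H_i(k)$, over all levels $k$, to within $11/M$. This condition prescribes a set of allowed levels for each value. We can therefore test it by dynamic programming over the values of $i$, recording the rounded probability placed on each level so far, and the last level used. A second dynamic program, over the bidders and the partial sums of their signatures, finds acceptable vectors with $\sum_i\lambda_i=\lambda$ if there are any.

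By \eqref{eq:estimate}, any profile found in this way is a $(17/M)$-PBNE. Also by \eqref{eq:estimate}, the profile of Lemma~\ref{lem:few} passes the test for its own $\Lambda$ and $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
Part (b) follows from Lemma~\ref{lem:search}. For (a), split every value into $nM$ copies of equal probability. By Theorem~\ref{thm:known}(a), the original auction has a monotone $(1/M)$-well-supported MBNE $\beta$. Let the $s$-th copy of $v$ bid at the lowest level where the distribution function of $\beta_i(v)$ reaches $s/(nM)$. This level is in the support of $\beta_i(v)$. Every tail changes by at most $1/(nM)$, so every winning probability changes by at most $1/M$. The split auction therefore has a monotone $(3/M)$-PBNE, and Lemma~\ref{lem:search} finds a monotone $\eps$-PBNE of it. Averaging over the copies of each value gives a monotone $\eps$-well-supported MBNE of $\mathcal A$.
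\end{proof}

\section{Conclusion and Future Work}

With independent private values and uniform tie-breaking, an equilibrium of a first-price auction can be found in polynomial time to any constant accuracy, and finding one to inverse-polynomial accuracy is PPAD-complete.

Our hard instances have polynomially many bids and values. In this respect they are weaker than those of~\cite{FGHK24}, which need only a constant number of each. We do not know the complexity of reaching an exponentially small error under IPV when the number of bids is fixed. We also leave open whether computing an exact equilibrium of an IPV CFPA is FIXP-complete, as it is for subjective priors~\cite{FGHLP23}.

\appendix

\section{Proof of Lemma~\ref{lem:thresholds}}\label{app:thresholds}

By \eqref{eq:d}, $\theta_{\bA,k}=\sigma_k/2$ and $\theta_{\bB,k}=\sigma_k$. This proves the lemma for the large bidders.

Let $i$ be small. Then $\theta_{i,k}=\bar\sigma/(3-\eta\rho)$, where, with all sums taken over $k^-<l\le k$,
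\[
\bar\sigma=\frac{\sum_l\sigma_l\bar\gamma_l}{\sum_l\bar\gamma_l}\in[\sigma_k-2\eta',\sigma_k],\qquad
\rho=\frac{\sum_l\bar h_l}{\sum_l\bar\gamma_l}\in[0,4].
\]
As $\bar\sigma\in[1/2,3/4]$, we get $\theta_{i,k}\ge1/6$ and $|\theta_{i,k}-\sigma_k/3|\le\eta$. Every active level $k$ is light, so $\sigma_{k+1}-\sigma_k=1/(4m)$. Consecutive thresholds therefore differ by at least $1/(12m)-2\eta\ge\eta'/2$.

Now let $\{l+1,l+2\}$ be a heavy pair of weight $\Gamma$, and let $k\in\{l+1,l+2\}$. Write $\theta=\theta_{i,l+3}$, $\sigma=\sigma_{l+1}$ and $t_r=\bar\gamma_{l+1}+\dots+\bar\gamma_r$. Then
\[
t_{l+3}=1+2\Gamma\le7K,\qquad t_k\le\frac{1+3\Gamma}{2}\le\frac34\,t_{l+3},\qquad
(\bar h_{l+1},\bar h_{l+2},\bar h_{l+3})=\Bigl(\frac72,0,\frac12\Bigr).
\]
By the definition of $\theta$,
\[
0=U_i(l+3;\theta)-U_i(l;\theta)\ge t_{l+3}(3\theta-\sigma)-14K\eta'-4\eta\theta .
\]
Consequently,
\begin{align*}
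U_i(k;\theta)-U_i(l;\theta)&\le t_k(3\theta-\sigma)-\tfrac72\eta\theta
\le\tfrac34(14K\eta'+4\eta\theta)-\tfrac72\eta\theta\\
&=\tfrac{7}{200}\eta-\tfrac12\eta\theta\le-\eta/25,
\end{align*}
where the last step uses $\theta\ge1/6$. So, at $v=\theta$, level $k$ is worse than both $l$ and $l+3$ by at least $\eta/25$. The difference $U_i(k;v)-U_i(l;v)$ is increasing in $v$, which settles $v\le\theta$. The difference $U_i(k;v)-U_i(l+3;v)$ is decreasing in $v$, which settles $v\ge\theta$.\qed

\section{Proof of Lemma~\ref{lem:expansion}}\label{app:expansion}

Fix $e=(i,k)$, write $\theta=\theta_{i,k}$, and let $D(v,T)=u_i(k,T;v)-u_i(k^-,T;v)$. This polynomial is affine in each variable separately, and is bounded by $2$ on the unit cube. So its first and second partial derivatives are bounded there by a constant.

Let $v_e=\theta+\Os(\delta)$ be the solution of \eqref{eq:value} for $\chi=0$. The slope of $D(\cdot,T^0)$ lies between $\delta/2$ and $\Os(\delta)$. Hence the value $v$ of a type with bias $\chi$ satisfies
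\[
v=v_e+\Os(\delta|\chi|+\delta^3),\qquad D(v,T^0)=\tfrac12\theta\delta^2\chi+\Os(\delta^4).
\]
As $T=T^0+\delta^2\zeta$ with $\zeta=\Os(1)$, Taylor's theorem gives
\[
G=\chi+\frac2\theta\,\nabla_TD(v_e,T^0)\cdot\zeta+\Os(\delta^2+\delta|\chi|).
\]
The middle term is linear in $z$, and we denote it by $(Jz)_e$.

For $j\ne i$ and $l\ge1$, differentiating \eqref{eq:H} at $T^0$ gives
\begin{align*}
\frac{\partial H_i(l,\cdot)}{\partial T_{j,l}}&=-\frac12+\sum_{r\ne i,j}\Bigl(\frac{T^0_{r,l}}3+\frac{T^0_{r,l+1}}6\Bigr)+\Os(\delta^2),\\
\frac{\partial H_i(l,\cdot)}{\partial T_{j,l+1}}&=-\frac12+\sum_{r\ne i,j}\Bigl(\frac{T^0_{r,l}}6+\frac{T^0_{r,l+1}}3\Bigr)+\Os(\delta^2).
\end{align*}
All other partial derivatives vanish. Since $v_e-b_l=\theta+\Os(\delta)$, comparison with \eqref{eq:S} shows that $J=S+\Os(\delta)$. Put $Q=(J-S)/\delta$.

Now suppose that $e$ and $e'=(j,l)$ are both odd. Then $S_{ee'}=0$, the coordinate $z_{e'}$ affects only $T_{j,l}$, and $D$ involves only the other bidders' tails at levels $k-1$, $k$ and $k+1$. So $Q_{ee'}=0$ unless $l=k$ and $j\ne i$. In that case,
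\[
\frac{\partial D}{\partial T_{j,k}}(v_e,T^0)=\frac{b_k-b_{k-1}}2-\frac\theta6\sum_{r\ne i,j}\bigl(T^0_{r,k-1}-T^0_{r,k+1}\bigr)+\Os(\delta^2).
\]
By the definition of the threshold, $b_k-b_{k-1}=\delta\sigma_k\bar\gamma_k=\delta\theta d_{i,k}$. Therefore
\[
Q_{ee'}=d_{i,k}-\frac13\sum_{r\ne i,j}(g_{r,k-1}+g_{r,k})+\Os(\delta).
\]
We redefine these entries of $Q$ by dropping the $\Os(\delta)$ term. This changes $\delta Qz$ only by $\Os(\delta^2)$.

As $k$ is odd, the levels $k-1$ and $k$ are either both light or form a heavy pair. If they are light, then $d_{i,k}\le3$, and the subtracted term lies between $0$ and $\frac23d_{i,k}$. If they are heavy, then $\{i,j\}=\{\bA,\bB\}$ and the subtracted term is zero. In that case $Q_{ee'}=d_{i,k}$, which is given by \eqref{eq:d}.\qed

\end{document}
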